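\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand\setsep{;\ }
\newcommand\C{\mathcal C}
\newcommand\F{\mathcal F}
\newcommand\U{\mathcal U}
\newcommand\en{\mathbb N}
\newcommand\rest{\mathord{\upharpoonright}}
\newcommand\ind{\mathbf 1}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{A smooth Banach space with no strictly convex renorming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in ZFC, a scattered compact space $K$ such that $\C(K)$ has an equivalent G\^ateaux smooth norm, even one with strictly convex dual, but no equivalent strictly convex norm. This solves a problem going back to M.~M.~Day (1955). The unit ball of $\C(K)$ admits no weakly continuous injection into a strictly convex space, in particular into a space with a projectional skeleton. Under Jensen's diamond principle, $\C(K)$ can moreover be made Lindel\"of and Sokolov in its weak topology.
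\end{abstract}
\maketitle

\section{Introduction and main results}

One of the main uses of systems of projections in nonseparable Banach spaces is to construct good equivalent norms. Amir and Lindenstrauss \cite{AL} obtained in this way strictly convex norms and G\^ateaux smooth norms on all weakly compactly generated spaces. Their method led to the notions of a retractional skeleton \cite{KubMi} and a projectional skeleton \cite{Kub}, which C\'uth and Kalenda \cite{CK} characterized in topological terms. Every Banach space with a projectional skeleton has an equivalent strictly convex norm \cite{Kub}.

It is an old question how much of this structure is forced by smoothness. Lindenstrauss \cite{Lin} asked whether every smooth space embeds into a weakly compactly generated one. This is false \cite{JL}, and a smooth space need not even admit a bounded linear injection into any $c_0(\Gamma)$ (the example is the space from \cite{CP}; see \cite[Chapter VI]{DGZ}). However, these counterexamples still have equivalent strictly convex norms. Let us recall the two notions.

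\begin{definition}
A norm $\|\cdot\|$ is \emph{strictly convex} if $\|u\|=\|v\|=\|\frac{u+v}2\|$ implies $u=v$. It is \emph{G\^ateaux smooth}, or just \emph{smooth}, if it is G\^ateaux differentiable at every nonzero point.
\end{definition}

Their comparison up to isomorphism goes back to Day \cite{Day}. He showed that $\ell_\infty$ has an equivalent strictly convex norm but no smooth one, and that $\ell_\infty(\Gamma)$ has neither if $\Gamma$ is uncountable. Whether a smooth space must have an equivalent strictly convex norm was left undecided and, to our knowledge, has remained open. Our main result gives a negative answer. It uses no additional set-theoretic axioms.

\begin{theorem}\label{t:day}
There is a scattered compact space $K$ of weight $\mathfrak c$ such that
\begin{enumerate}[\upshape (i)]
\item $\C(K)$ has an equivalent G\^ateaux smooth norm, whose dual norm is moreover strictly convex;
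\item $\C(K)$ has no equivalent strictly convex norm.
\end{enumerate}
\end{theorem}

The obstruction to strict convexity turns out to be purely topological.

\begin{definition}
A topological space $Z$ is \emph{fragmentable} if there is a metric $\rho$ on the set $Z$ such that every nonempty subset of $Z$ has nonempty relatively open subsets of arbitrarily small $\rho$-diameter.
\end{definition}

\begin{theorem}\label{t:top}
The space $K$ in Theorem~\ref{t:day} can be chosen so that $(B_{\C(K)},w)$ is not fragmentable and admits no continuous injection into $(Y,w)$ for any strictly convex normed space $Y$.
\end{theorem}

Since $\C(K)$ is an Asplund space whenever $K$ is scattered, we get the following strong negative answer to the question of Lindenstrauss.

\begin{corollary}\label{c:skeleton}
There is a smooth Asplund space whose unit ball admits no weak-to-weak continuous injection into a Banach space with a projectional skeleton.
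\end{corollary}

Smith \cite{Smi} proved that $\C(K)^*$ has an equivalent strictly convex dual norm whenever $K$ is a Gruenhage compact space (the definition is in the next section). Our space is Gruenhage, so his theorem has no counterpart for $\C(K)$ itself.

\begin{corollary}\label{c:gruenhage}
There is a Gruenhage compact space $K$ such that $\C(K)$ has no equivalent strictly convex norm.
\end{corollary}

These results follow from Theorem~\ref{t:main}, which is proved in Section~4. The space $K$ is the one-point compactification of a locally compact space $L$ which is mapped continuously and two-to-one onto a metrizable space of sequences. This mapping provides the dual norm. The terms of the sequences are names of compact open subsets of $L$ itself, so a sequence can record an attempt to maximize a given norm on characteristic functions. A generic sequence then yields a segment on which the norm is constant.

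Several ingredients are known. Finding a segment in a sphere by successive near-maximization is Day's argument, refined by Dashiell and Lindenstrauss \cite{DL}. Scattered compact spaces $K$ for which $\C(K)$ has no equivalent strictly convex norm were obtained from trees by Haydon \cite{Hay90,Hay99}. The link between strict convexity and the weak topology is studied in \cite{KM,OST}, and our proof of non-fragmentability follows the pattern of the game of Kenderov and Moors \cite{KM}. Refining a metric topology recursively to a locally compact one is a standard technique, see \cite{JKR}. Our dual norm is a simple case of Smith's construction. The new point is the space $L$, in which Day's argument and Smith's norm work simultaneously.

Further, we show that the example can be very close to having a skeleton.

\begin{definition}
Let $K$ be compact. A family $(r_s)_{s\in\Gamma}$ of continuous retractions of $K$, indexed by an up-directed set, is a \emph{retractional skeleton} if
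\begin{enumerate}[\upshape (R1)]
\item the range of each $r_s$ is metrizable;
\item $r_s\circ r_t=r_t\circ r_s=r_s$ whenever $s\le t$;
\item each increasing sequence $(s_n)$ in $\Gamma$ has a supremum $t$, and $r_{s_n}\to r_t$ pointwise;
\item the net $(r_s)_{s\in\Gamma}$ converges pointwise to the identity.
\end{enumerate}
\end{definition}

If $K$ has a retractional skeleton, then $\C(K)$ has a projectional skeleton \cite{Kub}. By \cite[Theorem 1.5]{CK}, a Banach space also has a projectional skeleton whenever its weak topology is monotonically Sokolov, a property which implies both the Lindel\"of and the Sokolov property \cite{RT}. In either case there is an equivalent strictly convex norm. The next theorem shows that this conclusion can fail, even for smooth spaces, if we omit (R3) or the monotonicity.

\begin{theorem}\label{t:diamond}
Let $\lambda$ be an uncountable regular cardinal. Assume $\diamondsuit(S)$ for some stationary set $S\subset\lambda$ of ordinals of cofinality $\omega$. Then there is a scattered compact space $K$ of weight $\lambda$ which has all the other properties from Theorems~\ref{t:day} and~\ref{t:top} and satisfies the following.
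\begin{enumerate}[\upshape (i)]
\item $K$ has a commuting family of retractions satisfying {\upshape(R1)}, {\upshape(R2)} and {\upshape(R4)}, such that each countable subset of $K$ lies in the range of one of them.
\item Each separable subspace of $\C(K)$ is contained in a separable $1$-complemented subspace.
\item If $\lambda=\omega_1$, then $(\C(K),w)$ is Lindel\"of and Sokolov.
\end{enumerate}
\end{theorem}

This theorem is proved in the last section. For $\lambda=\omega_1$ its hypothesis is Jensen's $\diamondsuit$. By a theorem of Shelah \cite{She}, the hypothesis holds for $\lambda=\kappa^+$ whenever $2^\kappa=\kappa^+$ and $\cf\kappa>\omega$. We do not know whether examples with these additional properties exist in ZFC.

\section{Preliminaries}

We write $\omega=\{0,1,2,\dots\}$, $\en=\omega\setminus\{0\}$ and $\mathfrak c=2^\omega$. Compact spaces are Hausdorff and normed spaces are real. The closed unit ball of a normed space $X$ is $B_X$, and $w$ and $w^*$ denote the weak and weak$^*$ topologies. The characteristic function of a set $U$ is $\ind_U$. We also use the following notions.
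\begin{itemize}
\item A space is \emph{scattered} if each of its nonempty subsets has a relatively isolated point.
\item A space is \emph{Gruenhage} \cite{Gru,Smi} if there are families $\U_n$, $n\in\omega$, of open sets with the following property. For any distinct points $p,q$ there is $n$ such that some member of $\U_n$ contains exactly one of them, and at least one of them lies in only finitely many members of $\U_n$.
\item A space $Z$ is \emph{Sokolov} \cite{Sok,Tka} if for any closed sets $F_n\subset Z^n$, $n\in\en$, there is a continuous mapping $r:Z\to Z$ whose range has a countable network and which, applied coordinatewise, maps each $F_n$ into itself.
\item For a stationary set $S\subset\lambda$, the principle $\diamondsuit(S)$ says that there are sets $Z_\delta\subset\delta$, $\delta\in S$, such that $\{\delta\in S\setsep Z\cap\delta=Z_\delta\}$ is stationary for every $Z\subset\lambda$.
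\end{itemize}

The next two statements contain the standard facts we need about norms and measures.

\begin{fact}\label{f:norms}
Let $X$ be a Banach space.
\begin{enumerate}[\upshape (a)]
\item An equivalent $w^*$-lower semicontinuous norm on $X^*$ is dual to an equivalent norm on $X$. If the former is strictly convex, the latter is G\^ateaux smooth.
\item Suppose that $\|\cdot\|^2=\sum_{j\in J}p_j^2$, where the $p_j$ are seminorms on $X$. If $\|u\|=\|v\|=\|\frac{u+v}2\|$, then $p_j(u)=p_j(v)=p_j(\frac{u+v}2)$ for each $j\in J$.
\end{enumerate}
\end{fact}

\begin{proof}
For (a) see \cite[Lemma 3.97 and Corollary 7.23]{FHHMZ}. For (b), the triangle inequality gives
\[
2p_j(u)^2+2p_j(v)^2-p_j(u+v)^2\ge(p_j(u)-p_j(v))^2\ge0 .
\]
The left-hand sides add up to zero, so each of them vanishes, and the assertion follows.
\end{proof}

\begin{fact}\label{f:scattered}
Let $K$ be a scattered compact space.
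\begin{enumerate}[\upshape (a)]
\item Each Radon measure on $K$ is carried by a countable set, so $\C(K)^*=\ell_1(K)$.
\item The weak and pointwise topologies coincide on bounded subsets of $\C(K)$.
\item If $G\subset K$ is open, then $\mu\mapsto|\mu|(G)$ is a $w^*$-lower semicontinuous seminorm on $\C(K)^*$.
\end{enumerate}
\end{fact}

\begin{proof}
Assertion (a) is Rudin's theorem, see \cite[Theorem 14.24]{FHHMZ}. It implies (b), because finitely supported measures are norm dense in $\ell_1(K)$. Finally, $|\mu|(G)$ is the supremum of $\mu(f)$ over all $f\in B_{\C(K)}$ vanishing outside $G$, which gives (c).
\end{proof}

\section{Nonmeager sets of sequences}

In this section we describe the metrizable spaces over which the examples are built. Fix an uncountable regular cardinal $\lambda$ and a cardinal $\theta\ge\lambda$. For the ZFC results only the case $\lambda=\omega_1$, $\theta=\mathfrak c$ is needed.

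The elements of $A=\lambda\times\theta$ are called \emph{letters}. The \emph{rank} of a letter $a=(\alpha,i)$ is $\rk a=\alpha$. Let $T$ be the set of all finite sequences of letters with strictly increasing ranks, including the empty sequence. The length of $s\in T$ is $|s|$. Let $\Omega\subset A^\omega$ be the set of all infinite sequences of letters with strictly increasing ranks. We consider $A$ discrete and give $\Omega$ the metrizable topology inherited from $A^\omega$. The nonempty clopen sets
\[
[s]=\{x\in\Omega\setsep x\text{ extends }s\},\qquad s\in T,
\]
form its base. The \emph{height} of $x\in\Omega$ is
\[
h(x)=\sup_{n\in\omega}\rk x(n).
\]
It is an ordinal below $\lambda$ of cofinality $\omega$, and it is strictly greater than each $\rk x(n)$.

A set $D\subset T$ is \emph{cofinal} if every element of $T$ has an extension in $D$. We say that $x\in\Omega$ \emph{meets} $D$ if $x\rest n\in D$ for some $n$. If $D$ is cofinal, then $\bigcup_{s\in D}[s]$ is open and dense. Conversely, if $G\subset\Omega$ is open and dense, then $\{s\in T\setsep[s]\subset G\}$ is cofinal. So the following definition agrees with the usual one.

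\begin{definition}
A set $E\subset\Omega$ is \emph{nonmeager} if for every countable family of cofinal subsets of $T$ there is $x\in E$ which meets all of them.
\end{definition}

\begin{lemma}\label{l:baire}
The set $\Omega$ is nonmeager. If $E_0\cup E_1$ is nonmeager, then so is $E_0$ or $E_1$.
\end{lemma}

\begin{proof}
Given cofinal sets $D_n$, choose inductively $s_n\in D_n$ so that $s_{n+1}$ properly extends $s_n$. Then $\bigcup_n s_n$ belongs to $\Omega$ and meets each $D_n$. If two countable families witness that $E_0$ and $E_1$ are meager, then their union witnesses that $E_0\cup E_1$ is meager.
\end{proof}

The next lemma is used only in Section~5. Sets containing at most one sequence of each height go back to Stone \cite{Sto}.

\begin{lemma}\label{l:thin}
Let $\theta=\lambda$ and assume $\diamondsuit(S)$ for a stationary set $S\subset\lambda$ of ordinals of cofinality $\omega$. Then there is a nonmeager set $E\subset\Omega$ on which $h$ is one-to-one.
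\end{lemma}

\begin{proof}
For $\delta<\lambda$ let $T_\delta$ consist of those $s\in T$ whose letters all lie in $\delta\times\delta$. These sets have cardinality less than $\lambda$ and form a continuous increasing chain with union $T$. Fix a bijection $b:\lambda\to\omega\times T$. There is a closed unbounded set $C\subset\lambda$ such that $b[\delta]=\omega\times T_\delta$ for $\delta\in C$. Let $(Z_\delta)_{\delta\in S}$ witness $\diamondsuit(S)$ and put
\[
D_n^\delta=\{s\setsep(n,s)\in b[Z_\delta]\}\subset T_\delta,\qquad \delta\in S\cap C,\ n\in\omega .
\]
Let $S'$ be the set of those $\delta\in S\cap C$ for which every element of $T_\delta$ has an extension in each $D^\delta_n$.

For $\delta\in S'$ fix ordinals $\alpha_n<\delta$ increasing to $\delta$. Choose $s_n\in D_n^\delta$ inductively so that $s_{n+1}$ extends $s_n$ and $s_n$ contains a letter of rank at least $\alpha_n$. To do so, first append to the previous sequence a letter $(\alpha,0)$ with $\alpha<\delta$ large enough, and then extend the result to an element of $D_n^\delta$. The sequence $x_\delta=\bigcup_ns_n$ belongs to $\Omega$, meets each $D_n^\delta$, and has height $\delta$. Set $E=\{x_\delta\setsep\delta\in S'\}$.

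Let $D_n\subset T$, $n\in\omega$, be cofinal. As $\lambda$ is regular and uncountable, there is a closed unbounded set $C'$ such that for $\delta\in C'$ every element of $T_\delta$ has an extension in each $D_n\cap T_\delta$. Put $Z=b^{-1}[\{(n,s)\setsep s\in D_n\}]$ and find $\delta\in S\cap C\cap C'$ with $Z\cap\delta=Z_\delta$. Then $D_n^\delta=D_n\cap T_\delta$ for all $n$. Hence $\delta\in S'$ and $x_\delta$ meets each $D_n$.
\end{proof}

\section{Proof of the main result}

We keep the notation of Section~3 and prove the following more precise statement.

\begin{theorem}\label{t:main}
Let $E\subset\Omega$ be nonmeager and $|E|\le\theta$. There are a compact space $K$ and a set $\F\subset\C(K)$ of $\{0,1\}$-valued functions such that
\begin{enumerate}[\upshape (i)]
\item $K$ is scattered, Gruenhage and of weight $|E|$;
\item $\C(K)^*$ has an equivalent strictly convex dual norm;
\item $(\F,w)$ is not fragmentable;
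\item if $Y$ is a normed space and $\Phi:(\F,w)\to(Y,w)$ is continuous, then there are distinct $f,g\in\F$ such that the norm of $Y$ is constant on the segment joining $\Phi(f)$ and $\Phi(g)$.
\end{enumerate}
\end{theorem}

Let us first deduce the ZFC results from Section~1. Take $\lambda=\omega_1$, $\theta=\mathfrak c$ and $E=\Omega$. This set has cardinality $\mathfrak c$ and is nonmeager by Lemma~\ref{l:baire}. Assertion (ii) and Fact~\ref{f:norms}(a) give Theorem~\ref{t:day}(i). If the space $Y$ in (iv) is strictly convex, then $\Phi(f)=\Phi(g)$, so $\Phi$ is not injective. Applied to the inclusion of $\F$ into $\C(K)$ with an equivalent norm, this gives Theorem~\ref{t:day}(ii). Theorem~\ref{t:top} follows as well, since $\F\subset B_{\C(K)}$ and fragmentability passes to subspaces. Both corollaries are then immediate.

We now construct $K$. Put $L=E\times\{0,1\}$, write $x^0=(x,0)$ and $x^1=(x,1)$, and let $\pi:L\to\Omega$ be given by $\pi(x^0)=\pi(x^1)=x$. For $s\in T$ and $\alpha<\lambda$ set
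\[
L(s)=\{p\in L\setsep\pi(p)\in[s]\},\qquad L_\alpha=\{p\in L\setsep h(\pi(p))\le\alpha\}.
\]
The height of a sequence exceeds the ranks of all its letters. Therefore
\begin{equation}\label{e:disjoint}
L(s)\cap L_\alpha=\emptyset\quad\text{whenever $s$ contains a letter of rank at least $\alpha$.}
\end{equation}
The following lemma defines the topology of $L$ and, at the same time, makes each letter a name of a compact open set.

\begin{lemma}\label{l:space}
There are a topology on $L$ and sets $W_a\subset L$, $a\in A$, with the following properties.
\begin{enumerate}[\upshape (a)]
\item $L$ is Hausdorff, $\pi$ is continuous, each $L_\alpha$ is open, and each point $x^0$ is isolated.
\item For each $\alpha<\lambda$, the sets $W_{(\alpha,i)}$, $i<\theta$, are exactly the compact open subsets of $L_\alpha$, possibly with repetitions.
\item For each $x\in E$ the sets
\[
N_m(x)=\{x^1\}\cup\bigcup_{n\ge m}\bigl(W_{x(n)}\cap L(x\rest n)\bigr),\qquad m\in\omega,
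\]
are countable, compact and open, and they form a neighborhood base at $x^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By recursion on $\alpha<\lambda$ we define a topology on $L_\alpha$ and the sets $W_a$ with $\rk a=\alpha$. We require that $L_\beta$ be an open subspace of $L_\alpha$ for $\beta<\alpha$, and that (a)--(c) hold in $L_\alpha$ for the ranks and heights not exceeding $\alpha$.

Suppose that this has been done below $\alpha$. Put $L_{<\alpha}=\bigcup_{\beta<\alpha}L_\beta$ and call a subset of $L_{<\alpha}$ open if its trace on each $L_\beta$ is open. Then each $L_\beta$ is an open subspace of $L_{<\alpha}$. So $L_{<\alpha}$ is Hausdorff, $\pi$ is continuous on it, and each of its points has a countable neighborhood.

Let $x\in E$ have height $\alpha$. Since $\rk x(n)<\alpha$, the set $W_{x(n)}$ is already defined and is a compact open subset of $L_{<\alpha}$. By the continuity of $\pi$, the set
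\[
R_n(x)=W_{x(n)}\cap L(x\rest n)
\]
is also compact and open in $L_{<\alpha}$, and hence countable. Thus the sets $N_m(x)$ are defined. They are countable and decrease with $m$.

Declare $G\subset L_\alpha$ to be open if $G\cap L_{<\alpha}$ is open in $L_{<\alpha}$ and, whenever $x^1\in G$ and $h(x)=\alpha$, the set $G$ contains some $N_m(x)$. This is a topology in which $L_{<\alpha}$ is an open subspace. Let $h(x)=\alpha$. The point $x^0$ is isolated. Since $N_m(x)\setminus\{x^1\}$ is an open subset of $L_{<\alpha}$, the sets $N_m(x)$ are open and form a base at $x^1$. They are compact, because each neighborhood of $x^1$ contains all but finitely many of the compact sets $R_n(x)$. As $N_m(x)\subset L(x\rest m)$, the mapping $\pi$ is continuous at $x^1$. Hence it is continuous on $L_\alpha$.

It follows that points with different images under $\pi$ have disjoint neighborhoods. The points $x^0$ and $x^1$ are separated by $\{x^0\}$ and $N_0(x)$ if $h(x)=\alpha$, and by the induction hypothesis if $h(x)<\alpha$. So $L_\alpha$ is Hausdorff.

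Since $|E|\le\theta$, the space $L_\alpha$ has a base of cardinality at most $\theta$. Each compact open set is a finite union of basic sets, so there are at most $\theta$ compact open sets, the empty set among them. Enumerate them as $W_{(\alpha,i)}$, $i<\theta$. This completes the recursion.

Finally, call a subset of $L=\bigcup_{\alpha<\lambda}L_\alpha$ open if its trace on each $L_\alpha$ is open. Each $L_\alpha$ is then an open subspace of $L$, and (a)--(c) follow.
\end{proof}

The space $L$ is locally compact, its compact subsets are countable, and the sets $L(s)$ are clopen in $L$. Let $K=L\cup\{\infty\}$ be its one-point compactification, and put
\[
I=\{x^0\setsep x\in E\},\qquad \F=\{\ind_U\setsep U\subset L\text{ is compact and open}\}\subset\C(K).
\]

\begin{proof}[Proof of Theorem~\ref{t:main}\,{\upshape(i)} and {\upshape(ii)}]
(i) Given a nonempty set $H\subset L$, choose $p\in H$ with $h(\pi(p))$ least possible. If $p=x^0$, then $p$ is isolated. If $p=x^1$, then $N_0(x)\cap H=\{p\}$. So $L$ is scattered, and so is $K$.

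For each $n$ the family $\{L(s)\setsep|s|=n\}$ consists of pairwise disjoint open sets. Given two distinct points of $K$, one of the sets $L(s)$ or the open set $I$ contains exactly one of them (note that $L(\emptyset)=L$). These families together with $\{I\}$ therefore witness that $K$ is Gruenhage. The set $E$ is infinite, and $K$ has $|E|$ points, $|E|$ of which are isolated. The weight of a compact space does not exceed its cardinality, so $K$ has weight $|E|$.

(ii) This follows from (i) and \cite[Theorem 7]{Smi}, but a direct proof is short. For $\mu\in\C(K)^*=\ell_1(K)$ put
\[
\|\mu\|^2=|\mu|(K)^2+\sum_{s\in T}2^{-|s|}\Bigl(|\mu|(L(s))^2+|\mu|(L(s)\cap I)^2\Bigr).
\]
By disjointness, $\sum_{|s|=n}|\mu|(L(s))^2\le|\mu|(K)^2$ for each $n$. Thus $|\mu|(K)\le\|\mu\|\le\sqrt5\,|\mu|(K)$, and $\|\cdot\|$ is an equivalent norm. Its square is the supremum of the finite partial sums, so it is $w^*$-lower semicontinuous by Fact~\ref{f:scattered}(c). Hence it is a dual norm.

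Suppose that $\|\mu\|=\|\nu\|=\|\sigma\|$, where $\sigma=\frac{\mu+\nu}2$. By Fact~\ref{f:norms}(b), the finite measures $|\mu|$, $|\nu|$ and $|\sigma|$ agree on $K$ and on all the sets $L(s)$ and $L(s)\cap I$. For $x\in E$ we have the decreasing intersections
\[
\bigcap_{n\in\omega}L(x\rest n)=\{x^0,x^1\},\qquad\bigcap_{n\in\omega}\bigl(L(x\rest n)\cap I\bigr)=\{x^0\}.
\]
Moreover, $K\setminus L(\emptyset)=\{\infty\}$. So the three measures agree on all singletons, that is,
\[
|\mu(\{p\})|=|\nu(\{p\})|=\tfrac12|\mu(\{p\})+\nu(\{p\})|,\qquad p\in K.
\]
This forces $\mu(\{p\})=\nu(\{p\})$ for each $p$, and hence $\mu=\nu$.
\end{proof}

To prove the remaining two assertions we attach to each $s\in T$ the sets
\[
V_s=\bigcup_{n<|s|}\bigl(W_{s(n)}\cap L(s\rest n)\bigr),\qquad
\F_s=\{\ind_U\in\F\setsep U\setminus L(s)=V_s\}.
\]
Thus $s$ prescribes the values of a function outside $L(s)$ and leaves them free on $L(s)$. The next lemma is the key step.

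\begin{lemma}\label{l:key}
The sets $\F_s$ have the following properties.
\begin{enumerate}[\upshape (a)]
\item Each $\F_s$ is nonempty, and $\F_t\subset\F_s$ whenever $t$ extends $s$.
\item If $G$ is an open subset of $(\F,w)$ and $G\cap\F_s\neq\emptyset$, then $s$ has an extension $t$ with $\F_t\subset G\cap\F_s$.
\item For each $x\in E$ the set $\bigcap_{m\in\omega}\F_{x\rest m}$ contains two distinct functions.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The set $V_s$ is compact and open. Since $W_{s(n)}\subset L_{\rk s(n)}$, it follows from \eqref{e:disjoint} that
\begin{equation}\label{e:V}
V_s\cap L(s)=\emptyset .
\end{equation}
So $\ind_{V_s}\in\F_s$. If $t$ extends $s$, then $L(t)\subset L(s)$ and $V_s\subset V_t\subset V_s\cup L(s)$. Hence $U\setminus L(t)=V_t$ implies $U\setminus L(s)=V_t\setminus L(s)=V_s$.

(b) Fix $\ind_U\in G\cap\F_s$. All members of $\F$ vanish at $\infty$. So, by Fact~\ref{f:scattered}(b), there is a finite set $J\subset L$ such that each member of $\F$ which agrees with $\ind_U$ on $J$ belongs to $G$. The set $U\cup J$ is countable, hence it is contained in $L_\alpha$ for some $\alpha<\lambda$. We may take $\alpha$ greater than the ranks of all letters of $s$. By Lemma~\ref{l:space}(b) there is a letter $a$ of rank $\alpha$ with $W_a=U$. Let $t\in T$ be $s$ followed by $a$. Then
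\[
V_t=V_s\cup(W_a\cap L(s))=(U\setminus L(s))\cup(U\cap L(s))=U.
\]
Thus each member of $\F_t$ agrees with $\ind_U$ outside $L(t)$. By \eqref{e:disjoint} we have $J\cap L(t)=\emptyset$, so $\F_t\subset G$. Also $\F_t\subset\F_s$ by (a).

(c) Put $N=N_0(x)$. For each $m$ we have $N=V_{x\rest m}\cup N_m(x)$ and $N_m(x)\cup\{x^0\}\subset L(x\rest m)$. By \eqref{e:V},
\[
N\setminus L(x\rest m)=(N\cup\{x^0\})\setminus L(x\rest m)=V_{x\rest m}.
\]
Both $N$ and $N\cup\{x^0\}$ are compact and open, so their characteristic functions belong to every $\F_{x\rest m}$. They are distinct, because $N=\{x^1\}\cup\bigcup_mV_{x\rest m}$ and, by \eqref{e:V}, the point $x^0$ lies in no $V_{x\rest m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}\,{\upshape(iii)} and {\upshape(iv)}]
(iii) Suppose that a metric $\rho$ witnesses the fragmentability of $(\F,w)$. For $n\in\en$ let $D_n$ be the set of those $s\in T$ for which $\F_s$ has $\rho$-diameter less than $1/n$. Given $s\in T$, there is an open set $G$ such that $G\cap\F_s$ is nonempty and has $\rho$-diameter less than $1/n$. By Lemma~\ref{l:key}(b), $s$ has an extension in $D_n$. So the sets $D_n$ are cofinal, and some $x\in E$ meets all of them. Then $\bigcap_m\F_{x\rest m}$ has at most one element, contrary to Lemma~\ref{l:key}(c).

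(iv) Put $C_s=\conv\Phi[\F_s]$. For a rational number $q>0$ let $D_q$ be the set of those $s\in T$ for which
\[
\text{either}\quad\|y\|\le q\ \text{ for all }y\in C_s,\qquad\text{or}\quad\|y\|>q\ \text{ for all }y\in C_s .
\]
We claim that $D_q$ is cofinal. Let $s\in T$. If $\|\Phi(f)\|\le q$ for all $f\in\F_s$, then $s\in D_q$. Otherwise there is $y^*\in B_{Y^*}$ such that the open set $G=\{f\in\F\setsep y^*(\Phi(f))>q\}$ intersects $\F_s$. By Lemma~\ref{l:key}(b), $s$ has an extension $t$ with $\F_t\subset G$. Then $\|y\|\ge y^*(y)>q$ for all $y\in C_t$, so $t\in D_q$.

Choose $x\in E$ which meets every $D_q$. By Lemma~\ref{l:key}(c) there are distinct $f,g\in\bigcap_m\F_{x\rest m}$. The segment joining $\Phi(f)$ and $\Phi(g)$ lies in each $C_{x\rest m}$. If it contained points $y,z$ with $\|y\|<\|z\|$, then $x$ could not meet $D_q$ for a rational $q$ with $\|y\|<q<\|z\|$. Hence the norm is constant on this segment.
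\end{proof}

\section{Examples with many retractions}

In this section we prove Theorem~\ref{t:diamond}. Assume its hypothesis and put $\theta=\lambda$. Let $E$ be a nonmeager set on which $h$ is one-to-one, provided by Lemma~\ref{l:thin}.

If $\lambda=\omega_1$, we first shrink $E$. Split the countable limit ordinals into two stationary sets and split $E$ accordingly, by height. One of the two parts is nonmeager by Lemma~\ref{l:baire}. So in this case we may assume that
\[
R=\{\delta<\omega_1\setsep\delta\text{ is a nonzero limit ordinal and }\delta\notin h[E]\}
\]
is stationary.

For each $\alpha<\lambda$, the elements of $T$ containing a letter of rank at least $\alpha$ form a cofinal set. So $h[E]$ is unbounded and $|E|=\lambda$. Let $K=L\cup\{\infty\}$ be the space built from $E$ in Section~4. By Theorem~\ref{t:main} and the paragraph following it, $K$ has weight $\lambda$ and has the other properties from Theorems~\ref{t:day} and~\ref{t:top}. The retractions come from the following lemma.

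\begin{lemma}\label{l:clopen}
Each $L_\alpha$ is clopen in $L$, and each countable subset of $L$ is contained in a countable clopen subset of $L$.
\end{lemma}

\begin{proof}
We know that $L_\alpha$ is open. If $h(x)>\alpha$, then some $x\rest n$ contains a letter of rank at least $\alpha$. By \eqref{e:disjoint}, $L(x\rest n)$ is a neighborhood of both $x^0$ and $x^1$ which misses $L_\alpha$. So $L_\alpha$ is closed.

Each countable set $C\subset L$ lies in some $L_\alpha$, and we prove the second assertion by induction on $\alpha$. We have $L_0=\emptyset$. If $\alpha$ is a successor or has uncountable cofinality, then it is not a value of $h$, and $C\subset L_\beta$ for some $\beta<\alpha$.

Let $\cf\alpha=\omega$ and choose $0=\alpha_0<\alpha_1<\cdots$ with supremum $\alpha$. The clopen sets $M_n=L_{\alpha_{n+1}}\setminus L_{\alpha_n}$ are pairwise disjoint. As $h$ is one-to-one on $E$, the set $H=L_\alpha\setminus\bigcup_nM_n$ has at most two points. Enlarging $C$ within $L_\alpha$, we may assume that it contains a neighborhood of each point of $H$. By the induction hypothesis there are countable clopen sets $U_n\supset C\cap M_n$. Put
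\[
U=H\cup\bigcup_{n\in\omega}(U_n\cap M_n).
\]
This set is countable and contains $C$. In particular it contains a neighborhood of each point of $H$, so it is open. Its complement $(L\setminus L_\alpha)\cup\bigcup_n(M_n\setminus U_n)$ is open too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:diamond}\,{\upshape(i)} and {\upshape(ii)}]
Let $\Gamma$ be the family of countable clopen subsets of $L$, directed by inclusion. For $U\in\Gamma$ define $r_U:K\to K$ by $r_U(p)=p$ for $p\in U$ and $r_U(p)=\infty$ otherwise. It is continuous at points of $L$ since $U$ is clopen in $L$. It is continuous at $\infty$ since $r_U^{-1}[H]=H\cap U$ is compact for each compact $H\subset L$. So $r_U$ is a retraction onto the countable, hence metrizable, compact set $U\cup\{\infty\}$. The identity $r_U\circ r_V=r_{U\cap V}$ gives commutativity and (R2). By Lemma~\ref{l:clopen}, each countable subset of $K$ is fixed pointwise by $r_U$ for all sufficiently large $U$. This gives (R4) and the rest of (i).

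The formula $P_Uf=f\circ r_U$ defines a norm one projection on $\C(K)$. Its range consists of the functions which equal $f(\infty)$ outside $U$. It is isometric to $\C(U\cup\{\infty\})$, so it is separable. Since compact subsets of $L$ are countable, each $f\in\C(K)$ equals $f(\infty)$ outside a countable set. By Lemma~\ref{l:clopen}, each separable subspace of $\C(K)$ therefore lies in the range of some $P_U$. This proves (ii).
\end{proof}

From now on let $\lambda=\omega_1$ and $X=\C(K)$. The use of a stationary set of heights below follows the examples of Pol \cite{Pol} and Sokolov \cite{Sok}. The way we derive the Lindel\"of property from projections is also known, cf.\ \cite{Ori}.

For $\delta<\omega_1$ the set $L_\delta$ is countable and clopen. Write
\[
K_\delta=L_\delta\cup\{\infty\},\qquad r_\delta=r_{L_\delta},\qquad P_\delta=P_{L_\delta},\qquad X_\delta=P_\delta X.
\]
The separable spaces $X_\delta$ increase with $\delta$ and cover $X$. Moreover, for $\delta\in R$,
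\begin{equation}\label{e:continuity}
K_\delta=\bigcup_{\beta<\delta}K_\beta\qquad\text{and}\qquad\bigcup_{\beta<\delta}X_\beta\text{ is norm dense in }X_\delta .
\end{equation}
The equality holds because $\delta\notin h[E]$. If $f\in X_\delta$ and $\varepsilon>0$, then the compact set $\{p\setsep|f(p)-f(\infty)|\ge\varepsilon\}$ is covered by the increasing open sets $L_\beta$, $\beta<\delta$. So it lies in one of them, and for this $\beta$ we get $\|f-P_\beta f\|_\infty\le\varepsilon$.

The following two propositions prove Theorem~\ref{t:diamond}(iii).

\begin{proposition}
The space $(X,w)$ is Lindel\"of.
\end{proposition}

\begin{proof}
Let $\U$ be a weakly open cover of $X$. For $f\in X$, a finite set $\Psi\subset B_{X^*}$ and $\varepsilon>0$ put
\[
O(f,\Psi,\varepsilon)=\{g\in X\setsep|\mu(g-f)|<\varepsilon\text{ for all }\mu\in\Psi\}.
\]
Let $e(f)$ be the supremum of those $\varepsilon\in(0,1]$ for which some $O(f,\Psi,\varepsilon)$ is contained in a member of $\U$. Then $e(f)>0$. The function $e$ is $1$-Lipschitz, since $O(g,\Psi,\varepsilon-\|f-g\|_\infty)\subset O(f,\Psi,\varepsilon)$ whenever $\|f-g\|_\infty<\varepsilon$. For each $f$ fix $\Psi_f$ and $G_f\in\U$ with $O(f,\Psi_f,e(f)/2)\subset G_f$.

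For $\beta<\omega_1$ let $Q_\beta$ be a countable norm dense subset of $X_\beta$. By Fact~\ref{f:scattered}(a) there is $\varphi(\beta)<\omega_1$ such that all measures from $\bigcup_{f\in Q_\beta}\Psi_f$ are carried by $K_{\varphi(\beta)}$. As $R$ is stationary, there is $\delta\in R$ with $\varphi(\beta)<\delta$ for all $\beta<\delta$. Put $Q=\bigcup_{\beta<\delta}Q_\beta$. We show that the countable family $\{G_f\setsep f\in Q\}$ covers $X$.

Let $g\in X$ and $g'=P_\delta g$. By \eqref{e:continuity} there is $f\in Q$ with $\|f-g'\|_\infty<e(g')/3$. Then $e(f)>2e(g')/3$, so $\|f-g'\|_\infty<e(f)/2$. Each $\mu\in\Psi_f$ is carried by $K_\delta$, where $g$ and $g'$ agree. Hence $|\mu(g-f)|=|\mu(g'-f)|<e(f)/2$, and so $g\in G_f$.
\end{proof}

\begin{proposition}
The space $(X,w)$ is Sokolov.
\end{proposition}

\begin{proof}
Let $F_n\subset X^n$, $n\in\en$, be weakly closed, and put $F_{n,k}=F_n\cap(kB_X)^n$ for $k\in\en$. For $\beta<\omega_1$ the space $(\mathbb R^{K_\beta})^n$ is second countable. So there is a countable set $H_{n,k,\beta}\subset F_{n,k}$ whose restrictions to $K_\beta$ are pointwise dense among the restrictions of all members of $F_{n,k}$. Choose $\psi(\beta)<\omega_1$ such that $H_{n,k,\beta}\subset(X_{\psi(\beta)})^n$ for all $n,k$. Then choose $\delta\in R$ with $\psi(\beta)<\delta$ for all $\beta<\delta$.

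The projection $P_\delta$ is weakly continuous. Its range is norm separable, so it has a countable network in the weak topology. Let $(f_1,\dots,f_n)\in F_{n,k}$, let $J\subset K$ be finite and let $\varepsilon>0$. By \eqref{e:continuity}, $r_\delta[J]\subset K_\beta$ for some $\beta<\delta$. Find $(g_1,\dots,g_n)\in H_{n,k,\beta}$ with $|g_i-f_i|<\varepsilon$ on $r_\delta[J]$ for each $i$. Since $g_i\in X_\delta$, we get
\[
|g_i(p)-P_\delta f_i(p)|=|g_i(r_\delta(p))-f_i(r_\delta(p))|<\varepsilon,\qquad p\in J,\ i\le n.
\]
Thus $(P_\delta f_1,\dots,P_\delta f_n)$ lies in the pointwise closure of the bounded set $F_{n,k}$. By Fact~\ref{f:scattered}(b) it lies in its weak closure, and hence in $F_n$. So $P_\delta$, applied coordinatewise, maps each $F_n$ into itself.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} D.~Amir and J.~Lindenstrauss, \emph{The structure of weakly compact sets in Banach spaces}, Ann. of Math. \textbf{88} (1968), 35--46.

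\bibitem{CP} K.~Ciesielski and R.~Pol, \emph{A weakly Lindel\"of function space $C(K)$ without any continuous injection into $c_0(\Gamma)$}, Bull. Polish Acad. Sci. Math. \textbf{32} (1984), 681--688.

\bibitem{CK} M.~C\'uth and O.~F.~K.~Kalenda, \emph{Monotone retractability and retractional skeletons}, J. Math. Anal. Appl. \textbf{423} (2015), 18--31.

\bibitem{DL} F.~K.~Dashiell and J.~Lindenstrauss, \emph{Some examples concerning strictly convex norms on $C(K)$ spaces}, Israel J. Math. \textbf{16} (1973), 329--342.

\bibitem{Day} M.~M.~Day, \emph{Strict convexity and smoothness of normed spaces}, Trans. Amer. Math. Soc. \textbf{78} (1955), 516--528.

\bibitem{DGZ} R.~Deville, G.~Godefroy and V.~Zizler, \emph{Smoothness and renormings in Banach spaces}, Longman, Harlow, 1993.

\bibitem{FHHMZ} M.~Fabian, P.~Habala, P.~H\'ajek, V.~Montesinos and V.~Zizler, \emph{Banach space theory. The basis for linear and nonlinear analysis}, Springer, New York, 2011.

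\bibitem{Gru} G.~Gruenhage, \emph{A note on Gul'ko compact spaces}, Proc. Amer. Math. Soc. \textbf{100} (1987), 371--376.

\bibitem{Hay90} R.~Haydon, \emph{A counterexample to several questions about scattered compact spaces}, Bull. London Math. Soc. \textbf{22} (1990), 261--268.

\bibitem{Hay99} R.~Haydon, \emph{Trees in renorming theory}, Proc. London Math. Soc. \textbf{78} (1999), 541--584.

\bibitem{JL} W.~B.~Johnson and J.~Lindenstrauss, \emph{Some remarks on weakly compactly generated Banach spaces}, Israel J. Math. \textbf{17} (1974), 219--230.

\bibitem{JKR} I.~Juh\'asz, K.~Kunen and M.~E.~Rudin, \emph{Two more hereditarily separable non-Lindel\"of spaces}, Canad. J. Math. \textbf{28} (1976), 998--1005.

\bibitem{KM} P.~S.~Kenderov and W.~B.~Moors, \emph{Fragmentability and sigma-fragmentability of Banach spaces}, J. London Math. Soc. \textbf{60} (1999), 203--223.

\bibitem{Kub} W.~Kubi\'s, \emph{Banach spaces with projectional skeletons}, J. Math. Anal. Appl. \textbf{350} (2009), 758--776.

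\bibitem{KubMi} W.~Kubi\'s and H.~Michalewski, \emph{Small Valdivia compact spaces}, Topology Appl. \textbf{153} (2006), 2560--2573.

\bibitem{Lin} J.~Lindenstrauss, \emph{Weakly compact sets -- their topological properties and the Banach spaces they generate}, in: Symposium on Infinite-Dimensional Topology, Ann. of Math. Studies 69, Princeton Univ. Press, 1972, 235--273.

\bibitem{Ori} J.~Orihuela, \emph{On weakly Lindel\"of Banach spaces}, in: Progress in Functional Analysis, North-Holland, Amsterdam, 1992, 279--291.

\bibitem{OST} J.~Orihuela, R.~J.~Smith and S.~Troyanski, \emph{Strictly convex norms and topology}, Proc. London Math. Soc. \textbf{104} (2012), 197--222.

\bibitem{Pol} R.~Pol, \emph{A function space $C(X)$ which is weakly Lindel\"of but not weakly compactly generated}, Studia Math. \textbf{64} (1979), 279--285.

\bibitem{RT} R.~Rojas-Hern\'andez and V.~V.~Tkachuk, \emph{A monotone version of the Sokolov property and monotone retractability in function spaces}, J. Math. Anal. Appl. \textbf{412} (2014), 125--137.

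\bibitem{She} S.~Shelah, \emph{Diamonds}, Proc. Amer. Math. Soc. \textbf{138} (2010), 2151--2161.

\bibitem{Smi} R.~J.~Smith, \emph{Gruenhage compacta and strictly convex dual norms}, J. Math. Anal. Appl. \textbf{350} (2009), 745--757.

\bibitem{Sok} G.~A.~Sokolov, \emph{Lindel\"of property and the iterated continuous function spaces}, Fund. Math. \textbf{143} (1993), 87--95.

\bibitem{Sto} A.~H.~Stone, \emph{On $\sigma$-discreteness and Borel isomorphism}, Amer. J. Math. \textbf{85} (1963), 655--666.

\bibitem{Tka} V.~V.~Tkachuk, \emph{A nice class extracted from $C_p$-theory}, Comment. Math. Univ. Carolin. \textbf{46} (2005), 503--513.

\end{thebibliography}
\end{document}
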